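# Canonical outputs make streaming algorithms nearly deterministic

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomized streaming algorithm is *pseudo-deterministic* if every input has a canonical output that the algorithm returns with probability at least $2/3$. Space lower bounds for such algorithms have been proved one problem at a time. We prove two general derandomization theorems, both of which hold even for algorithms with a random oracle.

First, suppose that a wrong output can be exposed by a nondeterministic streaming algorithm with $v$ bits of space. Then every $z$-bit pseudo-deterministic algorithm for streams of length $\ell$ can be replaced by a deterministic one with $O(zv+\log\ell)$ bits. The product $zv$ is optimal, and $v$ is logarithmic for missing items, duplicates, graph coloring and independent sets. In particular, pseudo-deterministic semi-streaming algorithms cannot color graphs of maximum degree $\Delta$ with $\exp(\Delta^{o(1)})$ colors.

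Second, suppose that the problem depends only on the *set* of items in the stream. Then a $z$-bit pseudo-deterministic algorithm yields deterministic coresets of size $O(z\log^2 n)$, where $n$ is the size of the universe. In particular, pseudo-deterministic $\alpha$-approximation of the number of distinct elements takes $\widetilde\Theta(n/\alpha)$ bits in insertion-only streams.

When deletions are allowed, both conclusions extend to adversarially robust algorithms that draw and store all their random bits at initialization.

## 1 Introduction

Two runs of a randomized streaming algorithm on the same input usually give different answers. Goldwasser, Grossman, Mohanty and Woodruff [GGMW20] asked which problems have small-space algorithms that avoid this. Such *pseudo-deterministic* algorithms also matter for adversarial robustness. Their outputs reveal almost nothing about their random bits, and lower bounds for them imply lower bounds for robust algorithms that rely on a stored random seed [Sto23].

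Pseudo-determinism can be exponentially stronger than determinism, as fingerprinting for equality shows. Yet for finding duplicates and nonzero coordinates [GGMW20], approximate counting [BKKS23, GGS23], and finding missing items [CS24], the two complexities have turned out to be nearly equal. Each of these results needed its own argument. For example, Chakrabarti and Stoeckl [CS24] obtain their bound by rebuilding a deterministic proof so that every step tolerates noise. No general way to transfer a deterministic bound has been available.

> *When can a pseudo-deterministic streaming algorithm be made deterministic?*

We answer this for two broad classes of problems. The first consists of problems whose wrong answers have short refutations. The second consists of all problems that ignore order and repetition, including estimation problems.

### 1.1 Groundwork for Our Results

A problem has a finite item set $\mathcal I$, a finite output set $\mathcal O$, and a set of *admissible* streams of length at most $\ell$. Each admissible stream $x$ has a nonempty set $P(x)\subseteq\mathcal O$ of valid outputs. By default, all streams of length at most $\ell$ are admissible.

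As in [CS24], a $z$-bit algorithm is a one-pass machine with at most $2^z$ states, where $z\ge1$. Computing its transitions is free. In particular, the algorithms we construct are non-uniform, and we make no claim about their running time.

- *Random seed.* The initial state is random, and the machine is otherwise deterministic.
- *Random oracle.* The algorithm is a distribution over deterministic machines, and the random choice costs no space. We also let it know its position in the stream for free, so this model includes algorithms that toss fresh coins.

An algorithm is *pseudo-deterministic* if there is a *canonical function* $f$ such that, on every admissible $x$, we have $f(x)\in P(x)$ and the algorithm outputs $f(x)$ with probability at least $2/3$. Our pseudo-deterministic algorithms may always use a random oracle.

An algorithm is *adversarially robust* if, with probability at least $2/3$, all its outputs are valid even when each item is chosen after seeing the earlier outputs [BJWY20].

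The two classes of problems are as follows.

- *Refutable problems.* A *$v$-bit refuter*, with $v\ge1$, is a nondeterministic automaton with at most $2^v$ states and a set of states $\mathrm{Rej}(o)$ for each output $o$. For admissible $x$, we require that $o\notin P(x)$ if and only if some run on $x$ ends in $\mathrm{Rej}(o)$.
- *Set problems.* Here $\mathcal I=[n]$, items may repeat, and $P(x)$ depends only on the set $S$ of items in $x$. We write it as $P(S)$.

In Missing Item Finding, $\mathrm{MIF}(n,\ell)$, the output must be an element of $[n]$ absent from the stream. A refuter remembers one item. For graph coloring and independent sets, it remembers one edge. For duplicates and nonzero coordinates, it guesses one coordinate and tracks its frequency. In all these cases $v$ is logarithmic, even when the output is long.

### 1.2 Our Results

> **Result 1.** If a problem has a $v$-bit refuter and a $z$-bit pseudo-deterministic algorithm, then it has a deterministic algorithm with $O(zv+\log\ell)$ bits of space.

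Thus, for problems with logarithmic refuters, every deterministic lower bound is also a pseudo-deterministic lower bound, up to one logarithmic factor. This includes the near-linear bounds for duplicates, nonzero coordinates and missing items. The theorem also accommodates promises such as a degree bound. Combined with the deterministic bounds of [ACS22, Ye25], it gives the following.

> **Result 2.** On simple $n$-vertex graphs of maximum degree $\Delta$, a pseudo-deterministic algorithm with $n\,\mathrm{polylog}(n)$ bits cannot color with $\exp(\Delta^{o(1)})$ colors, and can guarantee an independent set of size only $\widetilde O(n/\Delta^2)$.

In the same space, ordinary randomized algorithms use $\Delta+1$ colors [ACK19], and robust ones use $O(\Delta^3)$ colors [ACGS23].

A wrong *estimate* often has no short refutation. Our second theorem does not need one.

> **Result 3.** Suppose a set problem has a $z$-bit pseudo-deterministic algorithm for streams of a suitable polynomial length. Then every $S\subseteq[n]$ has a core $K\subseteq S$ of size $O(z\log^2 n)$ with the following property. For every $E\subseteq[n]$, one output is valid for all the sets $S'\cup E$ with $K\subseteq S'\subseteq S$. This output is determined by $E$ and an $O(z\log^3 n)$-bit deterministic summary of $S$.

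The full theorem gives a deterministic one-way blackboard protocol for $k$ players, with $O(z\log^3n)$ bits per player. Taking $S=[n]$ shows that estimating the number $F_0$ of distinct elements within a factor $\alpha$ needs $\Omega(n/(\alpha\log^2n))$ bits. A deterministic algorithm achieves $O(n/\alpha)$.

> **Result 4.** On streams with deletions, Results 1 and 3 also hold for adversarially robust random seed algorithms, at the cost of a factor $O(z)$ in stream length. In particular, such algorithms need $\Omega(n/(\alpha\log^2n))$ bits to estimate $F_0$ within a factor $\alpha$.

Gribelyuk, Lin, Woodruff, Yu and Zhou [GLW+26a, GLW+26b] recently obtained robust estimates of $F_0$ under deletions in polylogarithmic space. Their framework draws fresh random bits as it runs. Result 4 shows that a stored initial seed cannot replace those bits, even for an $n^{0.99}$-approximation.

| Problem | Randomized | Deterministic | Pseudo-deterministic (here) |
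|---|---|---|---|
| $\mathrm{MIF}(n,\ell)$, $\ell\le n/2$: space | $O(\log^2n)$ [Sto23] | $\Omega\big(\frac{\ell}{\log(2n/\ell)}\big)$ [Sto23] | $\Omega\big(\frac{\ell}{\log(2n/\ell)\log n}\big)$ |
| Semi-streaming coloring: colors | $\Delta+1$ [ACK19] | not $\exp(\Delta^{o(1)})$ [ACS22] | not $\exp(\Delta^{o(1)})$ |
| Semi-streaming independent set: size | $n/(\Delta+1)$ [ACK19] | $\widetilde O(n/\Delta^2)$ [Ye25] | $\widetilde O(n/\Delta^2)$ |
| $F_0$ within a factor $\alpha\ge2$: space | $O(\log n)$ | $\Theta(n/\alpha)$ [CK16] | $\Omega\big(\frac{n}{\alpha\log^2n}\big)$ |

*Table 1. Some consequences of the two derandomization theorems.*

### 1.3 Related Work

Gat and Goldwasser [GG11] introduced pseudo-determinism. For total search problems, pseudo-deterministic and deterministic *query* complexity are polynomially related [GGR13]. Equality rules out an unrestricted analogue for streams. Another separation is finding a nonzero row of a matrix [GGMW20], where refuting an answer means checking that an entire row is zero.

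The closest earlier streaming bound is that of [CS24], whose main term at constant error is $\Omega(\ell/(\log^2(2n/\ell)\log n))$ for MIF. In communication complexity, [GHR+26, Wat26] separate randomized from pseudo-deterministic protocols for particular partial functions. The attack on robust $F_0$ estimation in [GLW+24] applies to linear sketches, whereas Result 4 assumes no structure in the algorithm. The reduction behind Result 4 is due to Stoeckl [Sto23].

We use several ideas from learning theory. Littlestone's prediction rule is from [Lit88], with the multiclass version in [DSBS15]. Feldman and Xiao [FX15] bound Littlestone dimension by one-way communication. Aaronson [Aar05] derandomizes one-way protocols by correcting the receiver's mistakes, paying for a whole receiver input per correction. Short witnesses that a hypothesis lies outside a class are used in query learning [HPRW96, CF20], and [GGKM21] enlarges a class without increasing its dimension. The nearly constant classes in Section 5 resemble the good sets of stable regularity [MS14].

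## 2 Technical Overview

Both theorems work with *predictors*: functions that give an output for every possible continuation of the stream. A prefix $x$ has the canonical predictor $f_x(y)=f(xy)$. There can be far too many of these to store, so we replace them with predictors that have short descriptions and still give valid outputs.

### 2.1 Refutable Problems (Results 1 and 2; Theorems 4.3 and 4.4)

The canonical predictors form a class of Littlestone dimension $O(z)$. Hence a learner can identify any one of them after $O(z)$ corrections. Three difficulties prevent this from directly giving a small-space algorithm.

**Corrections are long.** A correction contains an entire continuation. However, we only need to correct a hypothesis when it risks giving an invalid output. That risk is witnessed by a refuter state. Given the state, the learner can find a suitable continuation itself, so $v$ bits suffice.

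**Hypotheses leave the class.** We must compress again after each item, so the dimension must not grow. We use the class of all functions that look canonical on every $O(z)$ points. It has the same dimension bound and is closed under reading an item. A hypothesis outside it can be corrected with $O(\log z)$ bits.

**Outputs are long.** Recording the right output at each correction could cost $z^2$ bits in total, which is useless for graph problems. These outputs can all be recovered from $O(\log z)$ copies of the algorithm's state, so together they cost only $O(z\log z)$ bits.

### 2.2 Set Problems (Result 3; Theorem 5.5)

We sample a small pool $T$ from $S$ and feed the algorithm many random blocks from the pool. After each block we round to a predictor that represents a whole class of blocks.

Take a random $e\in S$. We show that the new predictor usually *absorbs* $e$: for every continuation, some block containing $e$ gives the same canonical answer. Otherwise, one continuation would certify that $e$ was absent from the block, which contradicts an information bound. Pseudo-determinism lets us find that continuation by polynomially many adaptive queries to logarithmically many copies of the algorithm.

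Each block absorbs one item, but the pool can be reused. One pool therefore absorbs half of the remaining items. After $O(\log n)$ pools, every answer is canonical both for a stream containing only the pools and for a stream containing all of $S$.

## 3 Preliminaries

**Notation.** Logarithms and information quantities are in base 2. We write $xy$ for concatenation and $\lambda$ for the empty stream. Every finite set has a fixed order, to which "first" refers.

We use two standard estimates. By Pinsker's inequality, relative entropy at most $a$ implies total variation distance at most $\sqrt{a/2}$. By Hoeffding's inequality, if each of $r$ independent trials returns $o$ with probability at least $3/5$, then a majority return $o$ except with probability $e^{-r/50}$.

### 3.1 Useful Lemmas

Let $V$ be a class of possibly partial functions from a finite set $Y$ to $\mathcal O$. Let $V[y\to o]$ consist of the members that are defined at $y$ with value $o$.

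A *decision tree* queries a point of $Y$ at each internal node, and labels the outgoing edges with distinct values. A function *reaches* a leaf if it takes all the values specified on the path to that leaf. The *Littlestone dimension* $\dim V$ is the largest depth of a complete binary decision tree whose leaves are all reached by members of $V$. We set $\dim\varnothing=-1$.

Define the total function $p_V$ by letting $p_V(y)$ be the first $o$ that maximizes $\dim V[y\to o]$.

**Lemma 3.1** ([Lit88, DSBS15]). *If $V\ne\varnothing$ and $o\ne p_V(y)$, then $\dim V[y\to o]<\dim V$.*

*Proof.* Otherwise both $V[y\to o]$ and $V[y\to p_V(y)]$ have dimension $\dim V$. Joining their trees under a root that queries $y$ gives a deeper tree for $V$. ∎

Call a class $H$ *$z$-sketchable* if, using shared randomness, each $h\in H$ can be encoded in $z$ bits so that any given value $h(y)$ in its domain is decoded with probability at least $3/5$. Part (a) below is the argument of [FX15].

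**Lemma 3.2.** *Let $H$ be $z$-sketchable.*

*(a) $\dim H\le35z$.*

*(b) In a decision tree of depth at most $D$, where $D\ge1$, members of $H$ reach at most $2^{O(z\log(2D))}$ leaves.*

*Proof.* (a) Take a tree witnessing dimension $d$ and a uniform path $b\in\{0,1\}^d$. Let $M$ encode a fixed function that reaches its leaf, using shared randomness $R$. Given $b_{<i}$, the decoder knows the next query, and so predicts $b_i$ with probability at least $3/5$. With $H_2$ the binary entropy, Fano's inequality gives
$$z\ge\sum_{i=1}^d I(b_i;M\mid R,b_{<i})\ge d\,(1-H_2(2/5))\ge d/35.$$

(b) Choose one function for each reached leaf, and encode it $r=\lceil50\ln(2D)\rceil$ times independently. With probability at least $1/2$, majority decoding is right on every query along its true path, and so identifies its leaf. For some fixed randomness this succeeds for half of the reached leaves. Those leaves have distinct encodings, so at most $2^{rz+1}$ leaves are reached. ∎

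## 4 Derandomization for Refutable Problems

### 4.1 Setup

To allow promises, assume a *$c$-bit monitor*. This is a deterministic machine on streams of length at most $\ell$ whose state determines both the length of the stream and whether it is admissible. Without a promise, a counter with $c=\lceil\log(\ell+1)\rceil$ suffices.

Fix a $v$-bit refuter and a $z$-bit pseudo-deterministic algorithm with canonical function $f$. Put $d=35z$.

For a reachable monitor state $\kappa$, let $Y_\kappa$ be the set of continuations that lead from $\kappa$ to an admissible stream. Write $\kappa a$ for the state after a further item $a$. Define
$$H_\kappa=\{f_x:Y_\kappa\to\mathcal O\ :\ x\text{ leads to }\kappa\}.$$
This class is $z$-sketchable: encode a function by the algorithm's state on a prefix that represents it.

Let $\widehat H_\kappa$ consist of all $g:Y_\kappa\to\mathcal O$ that, on every set of at most $d+1$ points, agree with some member of $H_\kappa$.

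**Lemma 4.1.**

*(a) $\dim\widehat H_\kappa\le d$.*

*(b) In a decision tree of depth at most $d$, members of $\widehat H_\kappa$ reach at most $2^{O(z\log(2z))}$ leaves.*

*(c) If $g\in\widehat H_\kappa$, then the function $g_a(y)=g(ay)$ belongs to $\widehat H_{\kappa a}$.*

*Proof.* A path with at most $d+1$ queries that is followed by a member of $\widehat H_\kappa$ is also followed by a member of $H_\kappa$. So (a) and (b) follow from Lemma 3.2. For (c), if $g$ agrees with $f_x$ on $ay_1,\dots,ay_{d+1}$, then $g_a$ agrees with $f_{xa}$ on $y_1,\dots,y_{d+1}$. ∎

For $g:Y_\kappa\to\mathcal O$, define the set of refuter states
$$\mathrm{Bad}(g)=\{q:\text{for some }y\in Y_\kappa,\text{ a run from }q\text{ on }y\text{ ends in }\mathrm{Rej}(g(y))\}.$$
We call such a $y$ a *witness* for $q$. Let $\mathrm{Reach}(x)$ be the set of refuter states reachable on $x$. Then $g$ gives valid outputs on all admissible continuations of $x$ exactly when
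$$\mathrm{Reach}(x)\cap\mathrm{Bad}(g)=\varnothing.\tag{1}$$
In particular, we may replace $g$ by any predictor whose bad set is contained in $\mathrm{Bad}(g)$, without knowing $x$.

### 4.2 The Compression Step

**Listing 1.** $\mathrm{Compress}(h)$, for $h\in\widehat H_\kappa$.

Start with $V=\widehat H_\kappa$ and repeat the following.

1. Set $g=p_V$.
2. If $g\notin\widehat H_\kappa$, take the first tuple $(y_1,\dots,y_{d+1})$ on which $g$ agrees with no member of $H_\kappa$. Take the first $i$ with $h(y_i)\ne g(y_i)$, and set $y=y_i$. The *hint* is $i$.
3. Otherwise, if $\mathrm{Bad}(g)\setminus\mathrm{Bad}(h)$ is nonempty, take its first element $q$. Let $y$ be the first witness for $q\in\mathrm{Bad}(g)$. The *hint* is $q$.
4. Otherwise, return $g$.
5. Replace $V$ by $V[y\to h(y)]$.

**Lemma 4.2** (Compression). *The procedure returns some $g\in\widehat H_\kappa$ with $\mathrm{Bad}(g)\subseteq\mathrm{Bad}(h)$. As $h$ varies, the set $G_\kappa$ of returned functions has size $2^{O(z(v+\log(2z)))}$.*

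*Proof.* The index in line 2 exists because $h$ does agree with a member of $H_\kappa$ on the tuple. In line 3 we also have $h(y)\ne g(y)$, since otherwise $y$ would witness $q\in\mathrm{Bad}(h)$. By Lemma 3.1, every execution of line 5 lowers $\dim V$. Since $h$ stays in $V$, there are at most $d$ such executions. The returned function has the required properties by the tests in lines 2 and 3.

For the count, observe that **the query $y$ is determined by $V$ and the hint**, with no further reference to $h$. Fix a sequence of at most $d$ hints. It defines a decision tree whose nodes are classes $V$: the next hint determines the query, and its answer determines the next class. A node is a leaf if the hints have run out or the next hint does not apply to $p_V$.

If $h$ generates this hint sequence, then the leaf it reaches determines the returned function $p_V$. There are at most $(2^v+d+2)^d$ hint sequences. By Lemma 4.1(b), each accounts for at most $2^{O(z\log(2z))}$ functions. ∎

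**Theorem 4.3.** *A problem with a $c$-bit monitor, a $v$-bit refuter and a $z$-bit pseudo-deterministic algorithm has a deterministic algorithm with $c+O(zv)$ bits of space.*

*Proof.* If $z\ge2^v$, store $\mathrm{Reach}(x)$ and give the first output that it does not refute. So assume $z<2^v$, in which case $\log|G_\kappa|=O(zv)$.

The algorithm stores $\kappa$ and the index of a function $g\in G_\kappa$. Initially $g=\mathrm{Compress}(f_\lambda)$. On item $a$ it moves to $\kappa a$ and $\mathrm{Compress}(g_a)$, which is defined by Lemma 4.1(c). Whenever the stream is admissible, it outputs $g(\lambda)$.

We check that (1) always holds. It holds for $f_\lambda$ because canonical outputs are valid, and compression preserves it. Suppose it holds for $x$ and $g$, but $q'\in\mathrm{Reach}(xa)\cap\mathrm{Bad}(g_a)$, with witness $y$. Some $q\in\mathrm{Reach}(x)$ has a transition to $q'$ on $a$. Then $ay$ witnesses $q\in\mathrm{Bad}(g)$, a contradiction. So (1) is invariant, and $g(\lambda)$ is valid. ∎

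### 4.3 Streams without Repetitions

Graph algorithms usually assume that no edge arrives twice, and a small monitor cannot check this. We handle this promise for *avoidance problems*. In such a problem each output $o$ has a set $\mathrm{Conf}(o)\subseteq\mathcal I$ of conflicting items, and $o$ is valid exactly when none of them occurs.

**Theorem 4.4.** *Consider an avoidance problem with $|\mathcal I|\ge2$ and a $c$-bit monitor, in which subsequences of admissible streams are admissible. Suppose a $z$-bit algorithm is pseudo-deterministic on the admissible streams without repetitions. Then the problem has a deterministic algorithm with $c+O(z\log|\mathcal I|)$ bits.*

*Proof.* If $z\ge|\mathcal I|$, store the set of items. Otherwise, adjust the definitions as follows.

- Restrict $Y_\kappa$ to continuations without repetitions.
- Let $H_\kappa$ consist of the $f_x$ for prefixes $x$ without repetitions that lead to $\kappa$. Here $f_x$ is defined only on continuations disjoint from $x$.
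- Let $\widehat H_\kappa$ consist of the partial functions whose values at any $d+1$ or fewer points of their domain are all taken by one member of $H_\kappa$.

Parts (a) and (b) of Lemma 4.1 still hold, because Section 3.1 allows partial functions. For $F\subseteq\mathcal I$, call $(g,F)$ *closed* if $g\in\widehat H_\kappa$, its domain is $Y_\kappa\cap F^*$, and $\mathrm{Conf}(g(y))\subseteq F$ throughout that domain.

The algorithm maintains a closed pair such that no item of $F$ has occurred. Its output $g(\lambda)$ is then valid. It starts from $(f_\lambda,\mathcal I)$. It ignores items outside $F$, and does not pass them to the monitor. On $a\in F$ it moves to $\kappa a$ and $(g_a,F\setminus\{a\})$.

The retained subsequence is admissible, and $g_a\in\widehat H_{\kappa a}$ as in Lemma 4.1(c). Each value $g(ay)$ equals a valid output $f(xay)$, so it does not conflict with $a$. Hence the new pair is closed.

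It remains to compress a closed pair $(h,F_h)$ to a closed pair $(g,F)$ with $F\subseteq F_h$. In each round of Listing 1, replace lines 1–4 by the following.

Start from $F=\varnothing$. While some $y\in Y_\kappa\cap F^*$ has $\mathrm{Conf}(p_V(y))\not\subseteq F$, take the first such $y$ and add those conflicting items to $F$. There are two cases.

- If an item outside $F_h$ is ever added, use as the hint such an item from the earliest step at which this happens. Together with $V$, it identifies that step and its query $y$. All items of $y$ lie in $F_h$, so $h(y)$ is defined. Also $h(y)\ne p_V(y)$, because $\mathrm{Conf}(h(y))\subseteq F_h$.
- Otherwise, let $g$ be $p_V$ restricted to $Y_\kappa\cap F^*$, which lies in the domain of $h$. If $g\notin\widehat H_\kappa$, use an index hint as in line 2, with the tuple taken from the domain of $g$. If $g\in\widehat H_\kappa$, return the closed pair $(g,F)$.

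Every unsuccessful round lowers $\dim V$, every query is determined by $V$ and the hint, and the final $V$ determines the returned pair. The count in Lemma 4.2 therefore gives $2^{O(z\log|\mathcal I|)}$ possible pairs for each $\kappa$. Compressing initially and after every update proves the theorem. ∎

### 4.4 Obtaining Pseudo-Deterministic Lower Bounds

For coloring, the conflicting items are the monochromatic pairs. For an independent set of a prescribed size, they are the pairs inside the set. A monitor for maximum degree $\Delta$ uses $O(n\log n)$ bits. So Theorem 4.4 turns a pseudo-deterministic algorithm with $n\,\mathrm{polylog}(n)$ bits into a deterministic one with $n\,\mathrm{polylog}(n)$ bits and the same guarantee.

Assadi, Chen and Sun [ACS22, Result 1] prove that no such deterministic algorithm colors with $\exp(\Delta^{o(1)})$ colors, even when $\Delta$ is known. Ye [Ye25] proves that it can guarantee an independent set of size only $\widetilde O(n/\Delta^2)$. Both bounds are information-theoretic. This proves Result 2, in the parameter ranges of those bounds.

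Similarly, deterministic algorithms for $\mathrm{MIF}(n,\ell)$ need $\Omega(\ell/\log(2n/\ell))$ bits [Sto23]. Theorem 4.3 gives the pseudo-deterministic bound
$$\Omega\!\left(\frac{\ell}{\log(2n/\ell)\,\log n}\right).\tag{2}$$

### 4.5 Remarks on the Derandomization

**The product $zv$ is optimal.** Let the stream consist of $s$ strings $w_1,\dots,w_s\in\{0,1\}^v$, where $v\ge\log s$, followed by a pair $(i,w)$. The task is to decide whether $w_i=w$. A refuter guesses $i$ and stores $w_i$, using $O(v)$ bits. Storing a two-bit oracle hash of each string gives $z=O(s)$. A deterministic algorithm must distinguish all prefixes, and so needs $sv$ bits.

**One pass is essential.** Consider finding a nonzero coordinate of a vector under insertions and deletions, or reporting that there is none. This has a logarithmic refuter. Two passes solve it pseudo-deterministically in $\widetilde O(\sqrt n)$ bits: fingerprint $\sqrt n$ groups of coordinates, then store the first nonzero group. A deterministic two-pass algorithm solves equality, and so needs $\Omega(n)$ bits.

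## 5 Deterministic Coresets for Set Problems

### 5.1 Setup

Fix a set problem on $[n]$, with $n\ge2$, and a $z$-bit pseudo-deterministic algorithm with canonical function $f$. Let $k\le n$ be the number of players. We may assume $z\le n$, since otherwise each player can announce its whole set. Put
$$L=\lfloor\log n\rfloor+1,\qquad \varepsilon=\frac1{100knL},\qquad D=\frac{3500z}{\varepsilon},$$
$$r=\lceil50\ln(100(D+1))\rceil,\qquad m=2500rz.$$
Then $m=O(z\log n)$. We assume
$$\ell\ge kL(n+3)m+n,\tag{3}$$
whose right side is $O(knz\log^2n)$.

A *predictor at time $t$* is a function $g:[n]^{\le\ell-t}\to\mathcal O$. It is *$\eta$-typical* if some distribution $\mu$ on $[n]^t$ satisfies
$$\Pr_{x\sim\mu}[f(xy)\ne g(y)]\le\eta\quad\text{for every }y.$$
The function $f$ is $0$-typical at time $0$. If $\eta\le1/100$, running the algorithm on $xy$ with $x\sim\mu$ returns $g(y)$ with probability at least $3/5$.

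A *pool* is a sequence $T\in[n]^{3m}$. Let $\Pi$ be the set of injections $[m]\to[3m]$. Each $\pi\in\Pi$ gives a *block* $T_\pi=(T_{\pi(1)},\dots,T_{\pi(m)})$.

Given $g$ and $T$, put $h_\pi(y)=g(T_\pi y)$. Build a decision tree whose nodes are subsets of $\Pi$, starting from $\Pi$.

- A node $C$ is a leaf if, for every $y$, some value is taken by $h_\pi(y)$ for at least a $1-\varepsilon$ fraction of $\pi\in C$. Call this value $g_C(y)$.
- Otherwise, query the first $y$ for which this fails, and split $C$ according to $h_\pi(y)$.

Every split is proper, so the tree is finite. The *step* $(g,T,\pi)$ replaces $g$ by the predictor $g_C$ at time $t+m$, where $C$ is the leaf containing $\pi$.

**Lemma 5.1.** *Let $g$ be $\eta$-typical, with $\eta\le1/100$.*

*(a) Every $g_C$ is $(\eta+\varepsilon)$-typical.*

*(b) For every $C$ and $y$, some block $w$ from the pool has $g_C(y)=g(wy)$.*

*(c) For uniform $\pi$, the leaf has depth greater than $D$ with probability at most $1/100$.*

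*Proof.* For (a), use the prefix $xT_\pi$ with $x\sim\mu$ and $\pi$ uniform in $C$. Part (b) follows from the definition of $g_C$.

For (c), the class $\{h_\pi\}$ is $z$-sketchable: include $x\sim\mu$ in the shared randomness and send the state after $xT_\pi$. So its dimension is at most $35z$. At an internal node $C$ with query $y$, let $V=\{h_\pi:\pi\in C\}$. Given that $C$ is reached, the answer differs from $p_V(y)$ with probability greater than $\varepsilon$. When it does, the dimension drops, by Lemma 3.1. The expected depth is thus at most $35z/\varepsilon=D/100$. Apply Markov's inequality. ∎

### 5.2 One More Item Goes Unnoticed

The next lemma is an information argument in the style of [BJKS04]. It allows the incoming state $\sigma$ to depend arbitrarily on the pool, which is what lets us reuse the pool.

**Lemma 5.2** (Hiding). *Let $T$ be uniform in $W^{3m}$, for a nonempty $W\subseteq[n]$, and let $R$ be independent of $T$. Let $\sigma\in\{0,1\}^s$ and $Z$ be arbitrarily correlated with $(T,R)$. Choose $\pi\in\Pi$, $j\in[m]$ and $e\in W$ uniformly, independently of each other and of $(T,R,\sigma,Z)$.*

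*Let $B=T_\pi$, and let $B'$ be $B$ with its $j$th entry replaced by $e$. For every function $\Phi$ with values in $\{0,1\}^s$, the variables*
$$(Z,T,R,e,\Phi(R,\sigma,B))\quad\text{and}\quad(Z,T,R,e,\Phi(R,\sigma,B'))$$
*have total variation distance at most $3\sqrt{s/m}$.*

*Proof.* Let $X_1,\dots,X_{3m}$ be the entries of $T$ in an independent uniformly random order. Fill an array $u$ indexed by $[m]\times\{0,1\}$ by putting $X_{2m}$ in cell $(j,1)$, and $X_1,\dots,X_{2m-1}$ in the other cells in order. Let $u'$ be $u$ with $e$ in cell $(j,1)$.

For $b\in\{0,1\}^m$, write $u[b]=(u_{i,b_i})_{i\in[m]}$. Let $\Gamma(R,\sigma,u,j)$ be the total variation distance between the laws of $\Phi(R,\sigma,u[b])$ for uniform $b$ conditioned on $b_j=0$ and on $b_j=1$.

Given $(Z,T,R,\sigma,e)$, the sequence $u'[b]$ is distributed as $B$ when $b_j=0$, and as $B'$ when $b_j=1$. By convexity, it suffices to bound $\mathbb E\,\Gamma(R,\sigma,u',j)$.

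We first bound this quantity with $u$ in place of $u'$. Fix $(R,\sigma,u)$. The bits of a uniform $b$ are independent, so $\sum_i I(b_i;\Phi(R,\sigma,u[b]))\le s$. By Pinsker's inequality, the $i$th term is at least $\Gamma(R,\sigma,u,i)^2/2$. The random order makes $j$ independent of $(R,\sigma,u)$. Hence
$$\mathbb E\,\Gamma(R,\sigma,u,j)\le\sqrt{2s/m}.$$

We now pass from $u$ to $u'$. Let
$$a_i=\log|W|-H(X_i\mid R,\sigma,X_{<i}).$$
The sequence $X$ is uniform and independent of $R$, so $\sum_i a_i=I(X;\sigma\mid R)\le s$. It is exchangeable given $(R,\sigma)$, so the $a_i$ are nondecreasing. They are nonnegative, and therefore $a_{2m}\le s/m$.

By Pinsker's inequality, replacing $X_{2m}$ by $e$ changes the law of $(R,\sigma,X_1,\dots,X_{2m},j)$ by at most $\sqrt{s/m}$. Since $0\le\Gamma\le1$, its expectation changes by at most that much. Adding the two bounds proves the lemma. ∎

Say that a step from $g$ to $g_C$ *absorbs* $e$ if, for every $y$, some $w\in[n]^m$ satisfies all of the following: it contains $e$, its other entries come from $T$, and $g_C(y)=g(wy)$. The sequence $w$ may depend on $y$.

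**Lemma 5.3** (Absorption). *Let $T$ be uniform in $W^{3m}$. Let $g$ be a random $(1/100)$-typical predictor at a fixed time, arbitrarily correlated with $T$. Choose $\pi\in\Pi$ and $e\in W$ uniformly, independently of each other and of $(g,T)$. Then the step $(g,T,\pi)$ absorbs $e$ with probability at least $9/10$.*

*Proof.* Let $\rho$ be the probability that it does not. Consider the following test, which knows $(g,T,e)$ and makes at most $D+1$ queries to a function $h$.

1. Follow the tree for $(g,T)$ for at most $D$ queries. Reject unless this reaches a leaf $C$ whose step does not absorb $e$.
2. Take the first $y$ at which absorption fails. Accept if $h(y)=g_C(y)$, and reject otherwise.

Take $B,B'$ as in Lemma 5.2. For $h(y)=g(By)$, the test accepts with probability at least $\rho-1/100-\varepsilon$. This follows from Lemma 5.1(c) and the fact that $\pi$ is uniform in $C$ given $(g,T,e,C)$. For $h(y)=g(B'y)$, the test never accepts, by the choice of $y$.

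We simulate the test with $r$ copies of the algorithm. Let $R$ list their independent oracles. Give each copy an independent prefix from a distribution witnessing that $g$ is typical, and let $\sigma$ list the resulting states. Let $\Phi(R,\sigma,w)$ list the states after they also read $w$. To answer a query $y$, continue from these states and take the majority output.

For fixed $(g,T,e,w)$, each query on the test's true path is answered wrongly with probability at most $e^{-r/50}\le1/(100(D+1))$. So the simulation changes each acceptance probability by at most $1/100$.

Apply Lemma 5.2 with $Z=g$ and $s=rz$. The two simulated acceptance probabilities differ by at most $3\sqrt{rz/m}=6/100$. Therefore
$$\rho\le\frac1{100}+\varepsilon+\frac2{100}+\frac6{100}\le\frac1{10}.\qquad∎$$

### 5.3 Obtaining a Deterministic Protocol

A *schedule* is a sequence $(\pi_1,\dots,\pi_n)\in\Pi^n$. A *phase* from a predictor $g$, with a given pool and schedule, first sets $g_0(y)=g(Ty)$. It then obtains $g_i$ by the step $(g_{i-1},T,\pi_i)$, for $i=1,\dots,n$.

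Passing to $g_0$ does not increase $\eta$. By Lemma 5.1(a), all predictors reached from $f$ within $kL$ phases are $(1/100)$-typical. By (3), they still accept continuations of length $n$.

**Lemma 5.4.** *Let $g$ be reached from $f$ in fewer than $kL$ phases. There is a list of $n$ schedules, depending only on $g$, with the following property. For every nonempty $W\subseteq[n]$, some listed schedule and some pool in $W^{3m}$ give a phase in which at least half the elements of $W$ can be assigned to distinct steps that absorb them.*

*Proof.* Fix $W$. Independently choose a uniform pool, a uniform schedule and a uniform ordering $e_1,\dots,e_{|W|}$ of $W$. The predictor $g_{i-1}$ depends only on the pool and $\pi_{<i}$. By Lemma 5.3, step $i$ absorbs $e_i$ with probability at least $9/10$.

By Markov's inequality, at least half the $e_i$ are absorbed with probability at least $4/5$. So a random schedule admits a suitable pool and assignment with probability at least $4/5$.

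As in Newman's argument [New91], draw $n$ schedules independently. The probability that they all fail for some $W$ is at most $2^n5^{-n}<1$. ∎

**Theorem 5.5.** *There is a constant $C_0$ for which the following holds. Let $k\le n$, and suppose a set problem has a $z$-bit pseudo-deterministic algorithm for all streams of length at most $C_0knz\log^2n$. Then there is a deterministic protocol in which players holding $S_1,\dots,S_k\subseteq[n]$ write once each, in order, on a blackboard, such that:*

1. *Player $i$ writes $O(z\log^3n)$ bits, which specify a set $K_i\subseteq S_i$ of size $O(z\log^2n)$.*
2. *For every $E\subseteq[n]$, the blackboard and $E$ determine an output that lies in $P(S'\cup E)$ for all $S'$ with $\bigcup_iK_i\subseteq S'\subseteq\bigcup_iS_i$.*

*Proof.* The blackboard determines a current predictor, initially $f$. Player $i$ starts with $W=S_i$. While $W$ is nonempty, the player applies Lemma 5.4, writes the pool and the index of the schedule, and removes the assigned elements from $W$. The assignment itself is not written.

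Each player uses at most $L$ phases. Let $K_i$ be the set of items in that player's pools. Then $|K_i|\le3mL$, and the message has $O(mL\log n)$ bits. This proves part 1.

Let $g^*$ be the final predictor and let $y$ list $E$. The output is $g^*(y)$. Fix $S'$ as in part 2. We undo the steps from last to first, each time prepending items to the current continuation so that the predicted value stays the same.

- At a step assigned an element $e\in S'$, use absorption to prepend a sequence consisting of $e$ and pool items.
- At any other step, use Lemma 5.1(b) to prepend a block from the pool.
- At the start of a phase, prepend its pool.

This produces a stream $x$ with $g^*(y)=f(xy)$. Every item of $x$ lies in $S'$, because all the pools do. Every element of $S'$ occurs in $x$, because it was assigned to some step. Hence $g^*(y)\in P(S'\cup E)$. ∎

**Corollary 5.6.** *A pseudo-deterministic algorithm that outputs a value in $[F_0,\alpha F_0]$ on insertion-only streams of length at most $n^2$ needs $\Omega(n/(\alpha\log^2n))$ bits.*

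*Proof.* We may assume $z\le n/(C_0\log^2n)$. Apply Theorem 5.5 with $k=1$, $S_1=[n]$ and $E=\varnothing$. The output is at least $n$ and at most $\alpha|K_1|=O(\alpha z\log^2n)$. ∎

For the upper bound, split $[n]$ into groups of at most $\lfloor\alpha\rfloor$ items and keep one bit per group. Output $\lfloor\alpha\rfloor$ times the number of groups that have been hit.

### 5.4 Remarks on the Protocol

Theorem 5.5 gives a protocol rather than a streaming algorithm. The following example shows that this is unavoidable.

**Proposition 5.7.** *Some set problem has an $O(\log n)$-bit pseudo-deterministic algorithm, while deterministic algorithms for it need $\Omega(n^{1/3})$ bits.*

*Proof.* Items are triples $(i,b,a)\in[2N]\times\{0,1\}\times[4N^2]$, consisting of a layer, a bit and an address. Define $f$ by scanning the stream with a counter $t$, initially $0$.

- An item of layer at most $t$ is ignored.
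- An item of layer $t+1$ sets $b_{t+1}$ to its bit and increments $t$.
- The first item of layer greater than $t+1$ ends this process. With $a$ its address and $i=t+1$, the output is $(i,a,\beta)$. Here $\beta$ records whether an item of layer $i$ and address $a$ occurs in the stream. Such an item can only come later.

If the third case never occurs, the output is "equal" when $t=2N$ and $b_1\cdots b_N=b_{N+1}\cdots b_{2N}$, and "unequal" otherwise. Fingerprinting computes $f$ in $O(\log N)$ bits. Let $P(S)$ be the set of values of $f$ on streams whose item set is $S$.

Suppose a deterministic algorithm uses at most $N-1$ bits. We feed it the layers in order, with layer $i$ consisting of the items $(i,b_i,a)$ for $a$ in a nonempty set $A_i\subseteq U$. Initially $U=[4N^2]$. Given the state and $b_i$, at least $2^{|U|-N}$ choices of $A_i$ lead to one common state. Keep this family of choices. At most $N$ addresses in $U$ have constant membership across the family, and we delete them from $U$.

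Do this for the first $N$ layers, separately for each bit string. Two strings $b\ne b'$ reach the same state. Intersect their sets $U$, leaving at least $2N^2$ addresses, and continue for $N$ more layers with bits $b$.

All the resulting streams get the same output. It cannot be "equal" or "unequal", since both $bb$ and $b'b$ occur. If it is $(i,a,\beta)$, its validity on one of the streams implies that $a\in A_j$ for some $j>i$. So $a$ survived layer $i$, and another choice of $A_i$ makes $\beta$ wrong. Since $n=16N^3$, the bound follows. ∎

## 6 Consequences for Robust Random Seed Algorithms

Let $X$ be a set of streams of length at most $\ell$. Call a problem *restartable on $X$* if each $x\in X$ has a stream $\bar x$ of length at most $\ell$ with the following property. After any concatenation $u$ of pairs $x\bar x$, every $y\in X$ is allowed, subject to the overall length bound, and $P(uy)\subseteq P(y)$.

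For a problem on frequency vectors with deletions, $\bar x$ undoes $x$. For MIF, $\bar x$ is empty. The next lemma is Stoeckl's reduction [Sto23], in this generality.

**Lemma 6.1.** *Suppose a problem is restartable on $X$ and has a $z$-bit robust random seed algorithm for streams of length $(4z+8)\ell$. Then it has a $z$-bit pseudo-deterministic algorithm on $X$.*

*Proof.* The adversary tracks the conditional distribution of the seed. While some $x\in X$ has no final output of conditional probability at least $2/3$, it sends $x\bar x$ and conditions on the output after $x$. It does this at most $2z+4$ times.

Each round multiplies the prior mass of the consistent seeds by less than $2/3$. A seed that lasts for all $2z+4$ rounds therefore has prior probability less than $2^{-z-2}$. There are at most $2^z$ seeds, so the adversary stops earlier with probability at least $3/4$.

At a stopping point, the conditional distribution of the current state defines a $z$-bit algorithm with a canonical output on each $x\in X$. Suppose every stopping point had an invalid canonical output. The adversary could then send the corresponding stream and cause an error with probability at least $\frac34\cdot\frac23>\frac13$. So some stopping point gives a correct pseudo-deterministic algorithm. ∎

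Combining this lemma with Theorems 4.3 and 5.5 gives Result 4.

**Theorem 6.2.** *Consider a problem whose valid outputs depend only on the frequency vector. Suppose it has a $z$-bit robust random seed algorithm for streams of $(4z+8)\ell$ insertions and deletions.*

1. *If the problem has a $v$-bit refuter on streams of length at most $\ell$, then it has a deterministic algorithm for those streams with $O(zv+\log\ell)$ bits.*
2. *If it is a set problem on insertion-only streams, then the conclusions of Theorem 5.5 hold for every $k\le n$ with $\ell\ge C_0knz\log^2n$.*

*In particular, for large $n$, estimating $F_0$ within a factor $\alpha$ on streams of length $n^3$ requires $z=\Omega(n/(\alpha\log^2n))$, even when frequencies stay nonnegative.*

*Proof.* For part 1, let $X$ contain all streams of length at most $\ell$. For part 2, let $X$ contain the insertion-only ones, so that the adversary deletes only what it has just inserted. For the last statement we may assume $4z+8\le n$. Take $\ell=n^2$ and apply Corollary 5.6. ∎

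Applied to (2), Lemma 6.1 also gives an $\Omega(\sqrt\ell/\log n)$ bound for robust random seed algorithms for MIF. This sharpens the $\Omega(\sqrt{\ell/\log^3n})$ term of [CS24].
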